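\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\cL{{\mathcal L}}
\def\loc{\mathrm{loc}}
\def\Cov{\operatorname{Cov}}

\title[Nonradial threshold solutions]{Nonradial threshold solutions \\
 of a supercritical parabolic equation \\ and the Lepin exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p>(n+2)/(n-2)$, localized solutions of $u_t-\Delta u=u^p$ which separate
global existence from blow-up become singular in finite time. We identify the
singularity for a class of nonradial data which contains all Gaussians and the
characteristic functions of all boxes. It is asymptotically spherical, and it is
of type~I if and only if $p$ is smaller than the Lepin exponent $p_L$.
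Correlation inequalities take the place of the zero number. We also prove that
there is no nonconstant radial backward self-similar profile in the borderline
case $p=p_L$.
\end{abstract}

\maketitle

%------------------------------------------------------------------
\section{Introduction}

We study nonnegative solutions of the problem
\begin{equation} \label{Fuj}
\left\{\quad\begin{aligned}
u_t-\Delta u &= u^p, &\qquad& x\in\R^n,\ t>0, \\
u(x,0) &= u_0(x), &\qquad& x\in\R^n,
\end{aligned}\right.
\end{equation}
where $n\geq3$ and $u_0\in L^\infty(\R^n)$. The maximal existence time is
denoted by $T$. Given $u_0\geq0$, let $u_\lambda$ be the solution with initial
data $\lambda u_0$, and put
$$\lambda^*:=\sup\{\lambda>0: u_\lambda\hbox{ is global}\}.$$
If $0<\lambda^*<\infty$ then $u^*:=u_{\lambda^*}$ is a {\bf threshold solution}
in the terminology of \cite{Q17}. The study of such solutions goes back to
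\cite{NST}.

Three exponents will be relevant:
$$p_S:=\frac{n+2}{n-2},\qquad p_{JL}:=1+\frac4{n-4-2\sqrt{n-1}},\qquad
  p_L:=1+\frac6{n-10},$$
with $p_{JL}=p_L:=\infty$ if $n\leq10$. One has $p_S<p_{JL}\leq p_L$.
{\it Throughout the paper, $p>p_S$.} We write
$$m:=\frac2{p-1},\quad \kappa:=(p-1)^{-1/(p-1)},\quad
  u_*(x):=L|x|^{-m},\quad L^{p-1}:=m(n-2-m).$$
The following result is proved in \cite[Theorem 1]{Sou}; see \cite{CDZ,BS} for
bounded convex domains.

\begin{proposition} \label{prop-Sou}
Let $u_0\in C^1(\R^n)$ be bounded and $|\nabla u_0(x)|=o(|x|^{-m-1})$ as
$|x|\to\infty$. If $u$ is global then $t^{m/2}\|u(\cdot,t)\|_\infty\to0$ as
$t\to\infty$.
\end{proposition}

It is also shown in \cite{Sou} that threshold solutions with rapidly decaying
data blow up in finite time. We ask how they do so. Blow-up is of {\bf type I}
if $(T-t)^{m/2}\|u(\cdot,t)\|_\infty$ is bounded, and of {\bf type II}
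otherwise. Set
\begin{equation} \label{ss}
\tilde u(y,s):=(T-t)^{m/2}u(x,t),\qquad y=\frac x{\sqrt{T-t}},\quad s=-\log(T-t).
\end{equation}
The steady states of the equation for $\tilde u$ solve
\begin{equation} \label{eqw}
\Delta w-\tfrac12y\cdot\nabla w-\tfrac m2w+w^p=0 .
\end{equation}
A {\bf profile} is a positive solution $w\in C^2(\R^n)$ of \eqref{eqw}. We call
it {\bf bell-shaped} if it is radial, radially decreasing, and
$\Lambda w:=mw+y\cdot\nabla w$ has exactly one zero as a function of $r=|y|$.

Much is known in the radial case. Under mild assumptions, blow-up is of type~I
if $p<p_{JL}$ \cite{MM04,MM09,Mi11}, while type~II blow-up occurs if $p>p_{JL}$
\cite{HV}. Radial threshold solutions are analyzed in \cite{MM11}; their blow-up
is of type~II if $p>p_L$. All the classification results just quoted rely on
counting intersections, which is a one-dimensional tool.

Without radial symmetry, type~I estimates are available for time-increasing
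solutions \cite{FM}, which are not threshold solutions, and for perturbations of
particular self-similar solutions \cite{CRS}. They fail in general, even if
$p<p_{JL}$: positive type~II solutions for $p=3$, $n\geq5$ are constructed in
\cite{DMWZ}. As far as we know, neither the rate nor the shape of the threshold
singularity has been determined for data as simple as an anisotropic Gaussian or
the characteristic function of a cube. The following class contains both.

Let $Q:=[0,\infty)^n$. We call a function {\bf symmetric} if it is even in each
variable. A symmetric function is {\bf decreasing} (increasing) if it is
nonincreasing (nondecreasing) in each variable on $Q$. A symmetric function
$f\geq0$ is {\bf log-supermodular} if
\begin{equation} \label{lsm}
f(x\wedge x')f(x\vee x')\geq f(x)f(x'),\qquad x,x'\in Q,
\end{equation}
where $\wedge,\vee$ are the coordinatewise minimum and maximum.

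\begin{definition} \rm
A bounded function $u_0\geq0$ which tends to zero at infinity and does not
vanish a.e.\ is {\bf admissible} if
\begin{itemize}
\item[(A1)] $u_0$ is decreasing and log-supermodular;
\item[(A2)] $u_0(\theta x)/u_0(x)$ is decreasing for each $\theta>1$
 (with $0/0:=0$);
\item[(A3)] either $u_0$ has compact support, or $u_0\in C^1$, $\nabla u_0$ is
 bounded, and $|x_j\partial_iu_0|\leq K|x_i\partial_ju_0|$ for some $K\geq1$ and
 all $i,j$.
\end{itemize}
It is {\bf localized} if it has compact support or if
$|\nabla u_0(x)|=o(|x|^{-m-1})$.
\end{definition}

For arbitrary $a_1,\dots,a_n>0$, the functions
$$\exp\Bigl(-\sum a_ix_i^2\Bigr),\qquad
  \Bigl(1+\sum a_ix_i^2\Bigr)^{-q}\quad(q>m/2)$$
are admissible and localized. So is every nontrivial product $\prod g_i(x_i)$ of
bounded, even, compactly supported functions such that $\log g_i(e^\tau)$ is
concave and nonincreasing in $\tau$; this includes the characteristic function
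of $\prod[-a_i,a_i]$. No closeness to a radial function is required.

\begin{theorem} \label{thm-thr}
Let $u_0$ be admissible and localized. Then $0<\lambda^*<\infty$, the threshold
solution $u^*$ blows up at a finite time $T$, and $u^*(x,t)\leq C|x|^{-m}$ for
$T/2\leq t<T$.

{\rm(i)} If $p<p_L$ then the blow-up of $u^*$ is of type I, and
$\tilde u^*(\cdot,s)$ converges to a bell-shaped profile, uniformly in $\R^n$,
as $s\to\infty$. For every $\lambda>\lambda^*$, the blow-up of $u_\lambda$ is of
type I and $\tilde u_\lambda(\cdot,s)\to\kappa$ locally uniformly.

{\rm(ii)} If $p\geq p_L$ then the blow-up of $u^*$ is of type II, and
$\tilde u^*(\cdot,s)\to u_*$ locally uniformly in $\R^n\setminus\{0\}$.
\end{theorem}

Part (i) covers all supercritical exponents if $n\leq10$. Its main ingredient is
the next theorem, which is not restricted to threshold solutions. By part (ii),
its range of exponents is optimal.

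\begin{theorem} \label{thm-I}
Let $p<p_L$, let $u_0$ be admissible and $T<\infty$. Then the blow-up is of
type~I, and $\tilde u(\cdot,s)$ converges in $C^2_{\loc}(\R^n)$ either to
$\kappa$ or to a bell-shaped profile.
\end{theorem}

Nonconstant radial profiles exist if $p<p_L$ (see \cite{Lep} and the references
in \cite{PQ}), and they do not exist if $p>p_L$ \cite{Mi09}. Nonexistence for
$p=p_L$ was stated in \cite{Mi10}, but according to \cite[Section 1]{PQ} that
proof is incomplete. We settle this case, by an argument which also gives a
short proof for $p>p_L$.

\begin{theorem} \label{thm-Lep}
If $p\geq p_L$ then $\kappa$ is the only radial profile.
\end{theorem}

Finally, the threshold profile determines the height reached by global solutions
close to the threshold. Laws of this form are familiar from critical collapse in
general relativity \cite{Cho}. Put $\rho(y):=e^{-|y|^2/4}$.

\begin{theorem} \label{thm-scal}
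In the situation of Theorem~\ref{thm-thr}{\rm(i)}, let $w$ be the limit of
$\tilde u^*$ and let $\mu$ be the largest eigenvalue of
$\Delta-\frac12y\cdot\nabla-\frac m2+pw^{p-1}$ in $L^2(\rho\,dy)$. Then $\mu>1$
and
$$\lim_{\lambda\nearrow\lambda^*}
 \frac{\log\sup_{t>0}\|u_\lambda(\cdot,t)\|_\infty}{|\log(\lambda^*-\lambda)|}
 =\frac1{(p-1)\mu}.$$
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
 & $p_S<p<p_L$ & $p\geq p_L$\\ \hline
$\lambda<\lambda^*$ & decay to zero & decay to zero\\ \hline
$\lambda=\lambda^*$ & type I, bell-shaped limit & type II, limit $u_*$\\ \hline
$\lambda>\lambda^*$ & type I, limit $\kappa$ & limit $\kappa$ or $u_*$\\ \hline
\end{tabular}
\medskip
\caption{Behavior of $u_\lambda$ for admissible localized $u_0$.}
\label{tab}
\end{table}

Table~\ref{tab} collects the results. We do not treat data outside the
admissible class, and we do not discuss uniqueness of the bell-shaped profile.

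Let us indicate the method. The generator of the scaling,
\begin{equation} \label{Z}
Z:=mu+x\cdot\nabla u+2tu_t,
\end{equation}
solves the linearized equation. For radial solutions, the statement ``$Z$
changes sign at most once'' is preserved in time; single-crossing arguments of
this kind are used in \cite{MM11} and \cite[Proposition 2]{Q17}. We replace it
by the statement that $Z/\Phi$ is decreasing, where $\Phi$ is a positive
log-supermodular solution of the linearized equation. This is preserved thanks
to the correlation inequalities of Fortuin, Kasteleyn and Ginibre \cite{FKG} and
of Holley and Preston, which we take from \cite{KR}. Log-supermodularity also
forces all blow-up limits to be radial. If the limit is $u_*$ and $p<p_L$, we
show that a suitable covariance grows faster than the a priori bounds for $Z$
allow.

%=======================================================
\section{Preliminaries}

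For a smooth symmetric function $f$ we set $D_if:=x_i^{-1}\partial_if$; thus $f$
is decreasing if and only if $D_if\leq0$ for all $i$. A smooth positive
symmetric $f$ is log-supermodular if and only if $\partial_i\partial_j\log f\geq0$
in $Q$ for $i\neq j$. Products of log-supermodular functions are
log-supermodular. The following facts can be found in
\cite[Sections 2 and 3]{KR}; all integrals are assumed to converge.

\begin{proposition} \label{prop-KR}
{\rm(i)} Property \eqref{lsm} is preserved by integration with respect to some
of the variables.

{\rm(ii)} Let $f_1,f_2$ be probability densities on $Q$ with
$f_1(x\wedge x')f_2(x\vee x')\geq f_1(x)f_2(x')$ for all $x,x'$. Then
$\int hf_2\leq\int hf_1$ for each decreasing $h$.

{\rm(iii)} With respect to a log-supermodular probability density,
$\Cov(h_1,h_2)\geq0$ for all decreasing $h_1,h_2$.
\end{proposition}

\begin{lemma} \label{lem-lin}
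Let $V$ be bounded and continuous in $\R^n\times(t_0,t_1)$, with $V(\cdot,t)$
decreasing and $e^{V(\cdot,t)}$ log-supermodular. Let $\Phi,Z$ be polynomially
bounded solutions of $f_t=\Delta f+Vf$. Assume that $\Phi(\cdot,t_0)$ is
nontrivial, bounded, decreasing and log-supermodular, and that
$Z(\cdot,t_0)=h_0\Phi(\cdot,t_0)$ with $h_0$ decreasing. Then $\Phi(\cdot,t)$ is
decreasing and log-supermodular, and $(Z/\Phi)(\cdot,t)$ is decreasing, for
$t_0<t<t_1$.
\end{lemma}

\begin{proof}
By the Feynman--Kac formula, the solutions are pointwise limits of compositions
of operators $e^{\tau\Delta}$ and multiplications by $e^{\tau V(\cdot,t)}$. The
multiplications preserve all three properties, and $e^{\tau\Delta}$ preserves
decreasing functions. On symmetric functions, $e^{\tau\Delta}$ acts on $Q$ with
the kernel
$$G(x,x')=(\pi\tau)^{-n/2}\prod_i e^{-(x_i^2+x_i'^2)/4\tau}
  \cosh\frac{x_ix_i'}{2\tau},$$
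which satisfies \eqref{lsm} on $Q\times Q$. If $f$ is log-supermodular then
$G(x,x')f(x')$ satisfies \eqref{lsm} as well, so $e^{\tau\Delta}f$ is
log-supermodular by Proposition~\ref{prop-KR}(i). For $x\leq\bar x$, the
normalized densities $G(x,\cdot)f$ and $G(\bar x,\cdot)f$ satisfy the hypothesis
of Proposition~\ref{prop-KR}(ii). Hence
$e^{\tau\Delta}(hf)/e^{\tau\Delta}f$ is decreasing whenever $h$ is.
\end{proof}

From now on $V:=pu^{p-1}$, $Z$ is given by \eqref{Z}, and $\Phi$ is the solution
of $\Phi_t=\Delta\Phi+V\Phi$ with $\Phi(\cdot,0)=u_0$.

\begin{lemma} \label{lem-ord}
Let $u_0$ be admissible and $0<t_0\leq t<T$.

{\rm(i)} $u(\cdot,t)$ and $\Phi(\cdot,t)$ are decreasing and log-supermodular.
In particular, $\partial_i\partial_ju\geq0$ and $\partial_i\partial_jV\geq0$ in
$Q$ for $i\neq j$.

{\rm(ii)} $h(\cdot,t):=(Z/\Phi)(\cdot,t)$ is decreasing and nonconstant.

{\rm(iii)} There is $K=K(u_0,t_0)$ such that $|D_iu|\leq K|D_ju|$ for all $i,j$.
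\end{lemma}

\begin{proof}
(i) If $f>0$ is smooth, decreasing and log-supermodular, and $q>0$, then
$$\partial_i\partial_jf^q=qf^q\bigl(\partial_i\partial_j\log f
 +q\,\partial_i\log f\,\partial_j\log f\bigr)\geq0\quad\hbox{in }Q .$$
The solution $u$ is the increasing limit of the functions $u^{(k)}$, where
$u^{(0)}=0$ and $u^{(k+1)}$ solves the linear equation with potential
$(u^{(k)})^{p-1}$ and initial data $u_0$. Apply Lemma~\ref{lem-lin} inductively,
and then apply it to $\Phi$.

(ii) Let $f:=e^{\eps\Delta}u_0$. By (A2) and Lemma~\ref{lem-lin} with $V=0$, the
function $e^{\eps\Delta}[u_0(\theta\,\cdot)]/f$ is decreasing for $\theta>1$.
Its numerator equals $(e^{\theta^2\eps\Delta}u_0)(\theta x)$. Differentiating at
$\theta=1$ we see that $(x\cdot\nabla f+2\eps\Delta f)/f$ is decreasing. Let
$u^\eps$ solve the equation in \eqref{Fuj} for $t>\eps$ with
$u^\eps(\cdot,\eps)=f$. Define $Z^\eps$ by \eqref{Z}, and let $\Phi^\eps$ solve
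the equation linearized at $u^\eps$ with $\Phi^\eps(\cdot,\eps)=f$. At time
$\eps$,
$$Z^\eps/\Phi^\eps=m+(x\cdot\nabla f+2\eps\Delta f)/f+2\eps f^{p-1}$$
is decreasing. By Lemma~\ref{lem-lin} this remains true for $t>\eps$. Since
$u(\cdot,\eps)-f$ and $\Phi(\cdot,\eps)-f$ are $O(\eps)$ in $L^\infty$, we may
let $\eps\to0$.

The function $h_j:=\partial_jh\leq0$ satisfies, in the half-space $\{x_j>0\}$,
$$\partial_th_j-\Delta h_j-2\nabla\log\Phi\cdot\nabla h_j
 -2(\partial_j^2\log\Phi)h_j
 =2\sum_{i\neq j}(\partial_i\partial_j\log\Phi)h_i\leq0 .$$
If $h(\cdot,t)\equiv c$ for some $t$, the strong maximum principle gives
$\nabla h=0$, hence $Z=c\Phi$, at all earlier times. Letting $t\to0$ we obtain
$x\cdot\nabla u_0=(c-m)u_0$ in the sense of distributions. But a bounded
homogeneous function which tends to zero at infinity vanishes.

(iii) For $i\neq j$ the function $f:=x_j\partial_iu-Kx_i\partial_ju$ satisfies
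$$f_t-\Delta f-Vf=2(K-1)\partial_i\partial_ju\geq0
 \quad\hbox{in }\{x_i>0,\ x_j>0\}$$
and vanishes on the boundary of this set. So the inequality $f\geq0$ is
preserved in time. This proves (iii) under the second alternative in (A3).

If $u_0$ has compact support, it remains to verify the inequality at $t=t_0$.
Put $v:=e^{t_0\Delta}u_0$. Since $\partial_ju$ solves the linearized equation in
a half-space and $V$ is bounded for $t\leq t_0$, the functions
$|D_ju(\cdot,t_0)|$ and $|D_jv|$ are comparable (approximate by $u^\eps$). We
claim that $|D_jv|$ is comparable with $v$. As a function of $x_j$, $u_0$ is a
superposition of characteristic functions of intervals $[-a,a]$ with $a\leq R$.
Thus it suffices to consider $g:=e^{t_0\Delta}\chi_{[-a,a]}$ in one dimension.
Here $-g'(x)/(xg(x))=(1-\bar x/x)/(2t_0)$, where $\bar x\in[0,a]$ is a weighted
mean. This quotient lies in $[1/(4t_0),1/(2t_0)]$ for $x\geq2R$, and it extends
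to a positive continuous function of $(x,a)\in[0,2R]\times[0,R]$.
\end{proof}

We write $M(t):=u(0,t)=\|u(\cdot,t)\|_\infty$. Jensen's inequality gives the
classical estimate
\begin{equation} \label{Kap}
e^{\sigma\Delta}u(\cdot,t)\leq\kappa\sigma^{-m/2},\qquad 0<\sigma<T-t .
\end{equation}

\begin{lemma} \label{lem-bd}
Let $u_0$ be admissible and $0<t_0\leq t<T$.

{\rm(i)} If $Z(0,t_1)\leq0$ for some $t_1>0$ then $T=\infty$ and $t^{m/2}M(t)$ is
nonincreasing for $t\geq t_1$. If $T<\infty$ then $t^{m/2}M(t)$ is increasing.

{\rm(ii)} $u(x,t)\leq C(|x|^{-m}+(T-t)^{-m/2})$. If \eqref{Kap} holds for all
$\sigma>0$ then $u(x,t)\leq C|x|^{-m}$.

{\rm(iii)} If $x',x\in Q$ and $x'\leq x$ then
$|D_iV(x',t)|\geq K^{-3}|D_jV(x,t)|$ for all $i,j$. Moreover,
$|D_iV(x,t)|\leq C_0|x|^{-2}V(x/2,t)$, where $C_0:=3K^3$.
\end{lemma}

\begin{proof}
(i) If $Z(0,t_1)\leq0$ then $Z(\cdot,t_1)\leq0$ by Lemma~\ref{lem-ord}(ii), hence
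$Z\leq0$ for $t\geq t_1$. Now use $2(t^{m/2}M)'=t^{m/2-1}Z(0,t)$.

(ii) Join $x'$ to $x$ by a segment in the variables $x_1^2,\dots,x_n^2$.
Lemma~\ref{lem-ord}(iii) shows that $u(x,t)\leq u(x',t)$ if $K|x'|^2\leq|x|^2$.
Evaluate \eqref{Kap} at the origin with $\sigma=\min(|x|^2,(T-t)/2)$, or with
$\sigma=|x|^2$, respectively.

(iii) The functions $a_i:=|D_iV|$ satisfy $a_i\leq Ka_j$, and $a_i$ is
nonincreasing in $x_j$ for $j\neq i$. With $x'':=(x_1,x_2',\dots,x_n')$ we get
$$a_i(x')\geq K^{-1}a_2(x')\geq K^{-1}a_2(x'')\geq K^{-2}a_1(x'')
 \geq K^{-3}a_j(x).$$
Consequently,
$V(x/2)\geq\int_{1/2}^1\theta\sum_jx_j^2a_j(\theta x)\,d\theta
\geq\frac38K^{-3}|x|^2a_i(x)$.
\end{proof}

The proof of part (ii) of the next lemma uses an idea from \cite{BCMR}.

\begin{lemma} \label{lem-sup}
{\rm(i)} Let $0<\ell<L$ and $c_0\geq0$. There are $C,t_1>0$ such that each
solution with bounded data $u_0\leq\ell|x|^{-m}+c_0$ exists on $(0,t_1]$ and
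satisfies $u\leq C(t^{-m/2}+c_0)$ there. If $c_0=0$ then this is true for all
$t>0$.

{\rm(ii)} If $u_\lambda$ blows up at time $T$ and $\lambda'<\lambda$ then
$u_{\lambda'}$ exists beyond $T$.
\end{lemma}

\begin{proof}
(i) Choose $\ell_1<L$ and $\theta<1$ with $\theta\ell_1>\ell$. Put
$a:=\ell_1^{1-p}$ and $c:=2a(n-2-m)-2/m>0$. Then $\bar u:=(a|x|^2+ct)^{-m/2}$ is
a supersolution. Let $\zeta'=\zeta^p$, $\zeta(0)=c_0/(1-\theta)$. By convexity,
$\theta\bar u(x,t+\tau)+(1-\theta)\zeta(t)$ is a supersolution, and it lies above
$u_0$ for all small $\tau>0$.

(ii) The function $F(u):=u(1+cu^{p-1})^{-1/(p-1)}$ is concave, bounded, and
$F'(u)u^p=F(u)^p$. So $F(u_\lambda)$ is a bounded supersolution on $(0,T)$, and
$F(\lambda u_0)\geq\lambda'u_0$ if $c>0$ is small.
\end{proof}

We will need the following properties of radial solutions of \eqref{eqw}.
Parts (i) and (ii) are \cite[Lemma 2.1 and Theorem 1.1]{PQ}; for (iii) see
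\cite{Mi10,Q18}.

\begin{proposition} \label{prop-rad}
{\rm(i)} A nonconstant radial profile satisfies $w(0)>\kappa$ and
$rw_r/w=-m+O(r^{-2})$ as $r\to\infty$.

{\rm(ii)} If $p<p_L$ then the set of radial profiles is at most countable.

{\rm(iii)} $u_*$ is the only positive radial solution of \eqref{eqw} in
$\R^n\setminus\{0\}$ which is unbounded at the origin.
\end{proposition}

%=======================================================
\section{Proof of Theorem~\ref{thm-Lep}}

Let $w$ be a nonconstant radial profile. Set
$$\xi:=r^2/4,\qquad v(\xi):=w^{1-p}(r),\qquad b:=\frac p{p-1},\qquad
 k:=\frac n2-b .$$
The assumption $p\geq p_L$ is equivalent to $k\geq2b+2$, and \eqref{eqw} becomes
\begin{equation} \label{eqv}
\xi v''+\Bigl(\frac n2-\xi\Bigr)v'-b\xi\frac{v'^2}v+v=p-1 .
\end{equation}
Since $w(0)>\kappa$, we have $v'(0)>0$, and
$(1+n/2)v''(0)=bv'(0)^2/v(0)>0$. Let $(0,X)$ be the maximal interval on which
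$v''>0$. On this interval put
$$e:=1-\frac{\xi v'}v=\frac{\Lambda w}{mw}<1,\qquad
 \sigma:=\frac{\xi v''}{v'}>0 .$$
If $X=\infty$ then $e=O(1/\xi)$ as $\xi\to\infty$, by
Proposition~\ref{prop-rad}(i). In this section a dot denotes $\xi\,d/d\xi$.
Equation \eqref{eqv} reads $(1-e)(\sigma+k+be)+\xi e=(p-1)\xi/v$, and the
logarithmic derivative of the right-hand side is $e$. Differentiating, we obtain
\begin{equation} \label{sys}
\dot e=-(1-e)(\sigma+e),\qquad
\dot\sigma=\sigma(\xi+b-k-\sigma-2be)+be(1-e).
\end{equation}

{\it Step 1: $|e|<1$ and $\sigma<1$ on $(0,X)$.} The function $q:=\sigma/(1-e)$
satisfies $q(0+)=b/(1+n/2)<1/2$ and
$$\dot q=q\bigl(\xi+b-k-2q(1-e)-(2b+1)e\bigr)+be
 =\tfrac12(\xi+b-k-1)+\bigl(q-\tfrac12\bigr)c(\xi),$$
where $c$ is continuous. So $q$ can reach $1/2$ only at a point $\xi>k+1-b$, and
then $q>1/2$ afterwards. In that case $X=\infty$ and
$\dot e<-(1-e)(1+e)/2$ for large $\xi$, which contradicts $e\to0$. Hence $q<1/2$.
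This gives $\dot e>-(1-e)(1+e)/2$, so that $e>-1$ and $\sigma<(1-e)/2<1$.

{\it Step 2: a barrier.} Put $R:=be(1-e)/\sigma$ and
$$Y:=\frac{\dot\sigma}\sigma+2-3\sigma=\xi+b-k+2-4\sigma-2be+R .$$
Then $Y(0+)=3$. By \eqref{sys},
$$\dot R=-(1-2e)\bigl(b(1-e)+R\bigr)-R(Y-2+3\sigma).$$
We differentiate the second expression for $Y$, eliminate $\xi$ by means of the
same expression, and use $\sigma R=be(1-e)$. The result is
\begin{equation} \label{eqY}
\begin{aligned}
\dot Y={}&(1-4\sigma-R)Y+(k-2b-2)+12\sigma(1-\sigma)\\
 &+b\Bigl[2(1-e)\Bigl(\sigma+\frac{e^2}\sigma\Bigr)+4e-e^2\Bigr].
\end{aligned}
\end{equation}
The square bracket is nonnegative. This is clear if $e\geq0$. If $e<0$ then
$\sigma+e^2/\sigma\geq2|e|$ shows that it is at least $3e^2$. Since $k\geq2b+2$
and $0<\sigma<1$, we conclude that $Y>0$ on $(0,X)$. In particular
$\dot\sigma>-2\sigma$, so $\sigma$ cannot vanish at a finite point and
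$X=\infty$.

{\it Step 3: conclusion.} We now have $\dot\sigma=\sigma(\xi+O(1))+O(1/\xi)$. If
$\xi^2\sigma$ exceeded a sufficiently large constant at a large $\xi$, then
$\dot\sigma\geq\xi\sigma/2$ from that point on, contradicting $\sigma<1$. Thus
$\sigma=O(\xi^{-2})$. Similarly, \eqref{sys} shows that $e$ cannot remain
positive, and that $e<0$ after its first zero. Hence $1-4\sigma-R>0$ for large
$\xi$, and $Y$ is eventually increasing by \eqref{eqY}. Therefore
$\dot\sigma\geq(-2+c)\sigma$ for some $c>0$ and all large $\xi$. This contradicts
$\sigma=O(\xi^{-2})$. \qed

%=======================================================
\section{Proof of Theorem~\ref{thm-I}}

In this section $u_0$ is admissible and $T<\infty$. We transform $Z$ and $\Phi$
as in \eqref{ss}, and write $V=p\tilde u^{p-1}$. Then $\tilde Z$ and $\tilde\Phi$
solve
$$f_s=\cL f:=\Delta f-\tfrac12y\cdot\nabla f-\tfrac m2f+Vf,$$
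and
\begin{equation} \label{tZ}
\tilde Z=\Lambda\tilde u+te^s(2\tilde u_s+\Lambda\tilde u).
\end{equation}
The operator $\cL$ is symmetric in $L^2(\rho\,dy)$.
Lemma~\ref{lem-bd}(ii) and interior estimates for \eqref{Fuj} give, for large
$s$,
\begin{equation} \label{bounds}
\begin{gathered}
\tilde u\leq C(1+|y|^{-m}),\qquad |\nabla\tilde u|\leq C(1+|y|^{-m-1}),\\
|\tilde Z|\leq Ce^s(|y|+|y|^{-m-2}).
\end{gathered}
\end{equation}
Notice that $p>p_S$ means $2m+2<n$.

Let $E(f):=\int(\frac12|\nabla f|^2+\frac m4f^2-\frac1{p+1}f^{p+1})\rho$ be the
energy of Giga and Kohn \cite{GK}. If $\hat u$ is defined by \eqref{ss} with $T$
replaced by any $T'\leq T$ then, for $s\geq s'$,
\begin{equation} \label{GK}
\frac d{ds}E(\hat u)\leq-\int\hat u_s^2\rho,\qquad E(\hat u)\geq0,\qquad
\int\hat u^2(\cdot,s)\rho\leq CE(\hat u(\cdot,s'))^{2/(p+1)},
\end{equation}
where $C=C(n,p)$; see \cite[Proposition 4.3]{Sou}.

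\begin{lemma} \label{lem-sym}
If $s_k\to\infty$ and $\tilde u(\cdot,s_k)\to w$ in
$C^2_{\loc}(\R^n\setminus\{0\})$ then $w$ is a radial solution of \eqref{eqw} in
$\R^n\setminus\{0\}$.
\end{lemma}

\begin{proof}
By \eqref{GK}, $\tilde u_s^2\rho$ is integrable over $\R^n\times(s_1,\infty)$, so
$w$ solves \eqref{eqw}. Assume that $w$ is nonconstant and let $\cL_w$ be the
operator $\cL$ with $V=pw^{p-1}$. Then $w>0$ and
$\cL_w\partial_iw=\frac12\partial_iw$. By Lemma~\ref{lem-ord}(iii) no
$\partial_iw$ vanishes identically, hence $\partial_iw<0$ for $y_i>0$.

Fix $i\neq j$ and let $\Omega:=\{y_i>0,\ y_j>0\}$. Log-supermodularity gives
$\partial_i\partial_jw\geq\partial_iw\,\partial_jw/w>0$ in $\Omega$. Since
$\cL_w(y_i\partial_jw)=2\partial_i\partial_jw$, the functions
$$A:=-y_i\partial_jw-y_j\partial_iw>0,\qquad B:=y_i\partial_jw-y_j\partial_iw$$
satisfy $\cL_wA=-4\partial_i\partial_jw$ and $\cL_wB=0$ in $\Omega$, and $B=0$ on
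$\partial\Omega$. For $\zeta\in C_c^\infty(\R^n\setminus\{0\})$, Picone's
inequality yields
$$4\int_\Omega\frac{\partial_i\partial_jw}A\zeta^2B^2\rho
 \leq\int_\Omega\Bigl(|\nabla(\zeta B)|^2
   +\bigl(\tfrac m2-pw^{p-1}\bigr)\zeta^2B^2\Bigr)\rho
 =\int_\Omega|\nabla\zeta|^2B^2\rho .$$
We have $|B|\leq C(|y|+|y|^{-m})$ and $2m+2<n$. So the right-hand side tends to
zero along a sequence of cut-off functions $\zeta\to1$. Thus $B=0$ for all
$i,j$, and $w$ is radial.
\end{proof}

\begin{proposition} \label{prop-lim}
As $s\to\infty$, $\tilde u(\cdot,s)$ converges in
$C^2_{\loc}(\R^n\setminus\{0\})$ to a function $w$. Either $w=u_*$ and the
blow-up is of type II, or the blow-up is of type I, the convergence holds in
$C^2_{\loc}(\R^n)$, and $w$ is $\kappa$ or a bell-shaped profile.
\end{proposition}

\begin{proof}
By \eqref{bounds}, the $\omega$-limit set of $\tilde u$ in
$C^2_{\loc}(\R^n\setminus\{0\})$ is compact and connected. By
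Lemma~\ref{lem-sym} and Proposition~\ref{prop-rad}(iii), it consists of $0$,
$u_*$ or radial profiles. It is therefore countable, by
Proposition~\ref{prop-rad}(ii) and Theorem~\ref{thm-Lep}. So it is a single
point $w$. If $w=u_*$, the blow-up is obviously of type~II.

Let $w$ be bounded, and suppose that $\tilde u(0,s_k)\to\infty$ for some
$s_k\to\infty$. Let $t_k$ be the corresponding times and
$T_k:=t_k+M(t_k)^{1-p}$; then $T_k-t_k=o(T-t_k)$. Define $\hat u_k$ by
\eqref{ss} with $T_k$ in place of $T$. At $t=t_k$ we have $\hat u_k(0)=1$, and
$\nabla\hat u_k$ is bounded uniformly in $k$ because $t^{m/2}M(t)$ is
increasing. Hence $\int\hat u_k^2\rho\geq c>0$ at this time. At the earlier time
$t_k-\eta(T-t_k)$, the energy of $\hat u_k$ converges to
$E(\theta^mw(\theta\,\cdot))$, where $\theta^2=\eta/(1+\eta)$; here we use
\eqref{bounds} and dominated convergence. This number tends to zero as
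$\eta\to0$, which contradicts \eqref{GK}. So the blow-up is of type~I and the
convergence holds in $C^2_{\loc}(\R^n)$. Since $M'\leq M^p$, we have
$\tilde u(0,s)\geq\kappa$, so $w$ is a profile.

Assume that $w$ is nonconstant. By \eqref{tZ}, $e^{-s}\tilde Z\to T\Lambda w$
locally uniformly. If $\Lambda w(r)>0$ then Lemma~\ref{lem-ord}(ii) shows that
$\Lambda w\geq0$ on $[0,r]$. The zeros of $\Lambda w$ are simple because
$\cL_w\Lambda w=\Lambda w$. Thus there is at most one. If $\Lambda w>0$
everywhere, we multiply the identity
$$\cL_ww^p=w^p+p(p-1)w^{p-2}|\nabla w|^2$$
by $\rho\,\Lambda w$ and obtain $\int w^{p-2}|\nabla w|^2\Lambda w\,\rho=0$, a
contradiction. Hence $w$ is bell-shaped.
\end{proof}

Theorem~\ref{thm-I} follows from Proposition~\ref{prop-lim} and the next result.

\begin{proposition} \label{prop-main}
If $p<p_L$ then $w\neq u_*$.
\end{proposition}

\begin{proof}
Assume that $w=u_*$. Put $r:=|y|$, $c_*:=pL^{p-1}=(m+2)(n-2-m)$ and
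$A_i:=-r^4D_iV\geq0$. Then
\begin{equation} \label{cone}
r^2V\to c_*,\qquad A_i\to2c_*\qquad
 \hbox{locally uniformly in }\R^n\setminus\{0\}
\end{equation}
as $s\to\infty$. By Lemma~\ref{lem-bd}(iii) and \eqref{bounds},
\begin{equation} \label{Ai}
A_i\leq C_0r^2V(y/2,s)\ \hbox{ in }\R^n,\qquad A_i\leq C_1\ \hbox{ for }r\leq1 .
\end{equation}

{\it Step 1: the role of $p_L$.} Let $P(a):=c_*+a(a+n-2)$. If $p<p_{JL}$ then $P$
has no real root. If $p_{JL}\leq p<p_L$ then $(n-2)/2-m\geq1+\sqrt{n-1}>4$, so
$P$ is increasing on $[-m-4,\infty)$, and $P(-m-4)=2(3m+10-n)>0$. In both cases
we can fix $\eta\in(0,1)$ such that
$$P_0:=\inf_{a\geq\gamma}P(a)>0,\qquad\hbox{where }\ \gamma:=-m-4-5\eta .$$
Set $\nu:=1+\eta$.

{\it Step 2: test functions.} Given an even integer $N\geq4$, an integer $J$ and
$\delta>0$, put
$$\omega:=\prod_{j=1}^J(r^2+4^{-j}\delta^2)^{1/(2J)},\qquad
 \varphi:=\omega^\gamma,\qquad g:=r^N\omega^{2+\eta-N},\qquad\psi:=g\varphi .$$
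These functions are smooth, $\varphi$ and $\psi$ are bounded, and $\varphi$ is
log-supermodular since $\log\varphi$ is convex in $r^2$. In this proof a dot
denotes $r\,d/dr$. The function
$$\chi:=\frac{\dot\omega}\omega
 =\frac1J\sum_{j=1}^J\frac{r^2}{r^2+4^{-j}\delta^2}\in[0,1)$$
satisfies $|\dot\chi|+|\ddot\chi|\leq C/J$ and
$1-\chi+|\dot\chi|\leq C\delta^2/r^2$, with an absolute constant $C$. The
logarithmic derivatives of $\varphi$, $g$ and $\psi$ are
$$\alpha:=\gamma\chi\geq\gamma,\qquad
 \theta:=N-(N-2-\eta)\chi\geq2+\eta,\qquad\beta:=\alpha+\theta\geq\gamma .$$
In particular, $g$ is increasing and $D_ig=\theta g/r^2$. Define
$$\begin{aligned}
F_1&:=\frac{\cL\varphi}\varphi
 =V+\frac{\alpha(\alpha+n-2)+\dot\alpha}{r^2}-\frac{\alpha+m}2,\\
F_2&:=\frac{(\cL-\nu)\psi}\varphi
 =g\Bigl(V+\frac{\beta(\beta+n-2)+\dot\beta}{r^2}-\frac{\beta+m}2-\nu\Bigr).
\end{aligned}$$
The choice of $\gamma$ gives $-(\beta+m)/2-\nu=\eta+O(1-\chi)$. On radial
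functions, $D_i$ acts as $r^{-2}$ times the dot. Therefore
\begin{align}
-r^4D_iF_1&=A_i+2\alpha(\alpha+n-2)+\mathcal E_1, \label{F1}\\
r^4g^{-1}D_iF_2&=\theta r^2V-A_i+(\theta-2)\beta(\beta+n-2)+\eta\theta r^2
 +\mathcal E_2, \label{F2}
\end{align}
where $|\mathcal E_1|+|\mathcal E_2|\leq C(n,p,N)(J^{-1}+\delta^2)$.

We first choose $N$ so large that $(\theta-2)\beta(\beta+n-2)\geq C_1+1$ whenever
$\theta,\beta\geq N/2$. Then we choose $J$ and $\delta$ such that
$|\mathcal E_1|+|\mathcal E_2|\leq\min(1,\eta P_0/2)$. Set
$G:=\int\psi\rho\big/\int\varphi\rho$.

{\it Step 3: there is $s_0$ such that $aF_1-F_2$ is decreasing for all
$s\geq s_0$ and $a\in[0,G]$.} We distinguish three regions.

Let $r\leq r_1$, where $r_1\leq1$ is small. Then $\theta,\beta\geq N/2$, and
$D_iF_2\geq0$ by \eqref{F2} and \eqref{Ai}. The function $F_1-V$ is smooth,
radial and independent of $s$, so $|D_i(F_1-V)|\leq C_2$ for $r\leq1$. We apply
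Lemma~\ref{lem-bd}(iii) with the point $(r_1,\dots,r_1)$ and use \eqref{cone}.
For large $s$ this gives $-D_iV\geq K^{-3}c_*(nr_1^2)^{-2}$ in the whole ball
$\{r\leq r_1\}$. We fix $r_1$ so that this number exceeds $C_2$. Then
$D_iF_1\leq0$.

Let $r\geq R$, where $R$ is large. By \eqref{F1}, $D_iF_1\leq Cr^{-4}$. Since $V$
is decreasing, \eqref{cone} shows that $C_0V(y/2,s)\leq\eta/2$ for $r\geq R$ and
large $s$. Hence $D_iF_2\geq\eta gr^{-2}$ by \eqref{F2} and \eqref{Ai}. As
$g\to\infty$ for $r\to\infty$, we can fix $R$ such that
$D_i(aF_1-F_2)\leq0$ for $r\geq R$ and large $s$.

Finally, let $r_1\leq r\leq R$. By \eqref{cone}, the right-hand side of
\eqref{F1} equals $2P(\alpha)+\mathcal E_1+o(1)$, and that of \eqref{F2} is at
least $(\theta-2)P(\beta)+\mathcal E_2+o(1)$. Both are positive for large $s$.

{\it Step 4: growth of a covariance.} Let $I(s):=\int\tilde\Phi\varphi\rho$. We
take covariances with respect to the log-supermodular probability density
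$\tilde\Phi\varphi\rho/I$. Put
$$a(s):=\frac1I\int\tilde\Phi\psi\rho,\qquad
 H(s):=\int\tilde Z\,(a\varphi-\psi)\rho=-I\Cov(h,g),$$
where $h=\tilde Z/\tilde\Phi$. Since $\tilde\Phi$ is decreasing and $g$ is
increasing, Proposition~\ref{prop-KR}(iii) for the density proportional to
$\varphi\rho$ gives $0\leq a\leq G$.

We claim that $H>0$. If $f\in C_c^\infty(\R^n\setminus\{0\})$ is symmetric then
$g\pm\eps f$ is increasing for small $\eps$, so
$\eps|\Cov(h,f)|\leq-\Cov(h,g)$. Thus $H\geq0$, and $H=0$ would force $h$ to be
constant, contrary to Lemma~\ref{lem-ord}(ii).

The symmetry of $\cL$ yields
$$H'-\nu H=\int\tilde Z\,\bigl(aF_1-F_2+a'-\nu a\bigr)\varphi\rho .$$
The same computation applies with $\tilde\Phi$ in place of $\tilde Z$, and then
$H$ is replaced by zero. So the function in parentheses has mean zero. By Step~3
and Proposition~\ref{prop-KR}(iii),
$$H'-\nu H=I\Cov(h,aF_1-F_2)\geq0,\qquad s\geq s_0 .$$
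Consequently $H(s)\geq ce^{\nu s}$ with $c>0$ and $\nu>1$. On the other hand,
$H(s)\leq Ce^s$ by \eqref{bounds}, because $\varphi$, $\psi$ and $a$ are bounded
and $m+2<n$. This is a contradiction.
\end{proof}

%=======================================================
\section{Proofs of Theorems~\ref{thm-thr} and \ref{thm-scal}}

\begin{lemma} \label{lem-ell}
If $w$ is a bell-shaped profile then $\ell:=\lim_{r\to\infty}r^mw(r)<L$.
\end{lemma}

\begin{proof}
Let $r_0$ be the zero of $\Lambda w$. The function $f:=r^mw$ satisfies
$f'(r_0)=0$, $f'<0$ on $(r_0,\infty)$, and
$$\bigl(r^{n-1-2m}e^{-r^2/4}f'\bigr)'=-r^{n-3-2m}e^{-r^2/4}(f^p-L^{p-1}f).$$
If $\ell\geq L$ then the right-hand side is negative for $r>r_0$. Hence
$f'\to-\infty$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-thr}]
We have $\lambda^*>0$ by Lemma~\ref{lem-sup}(i) and $\lambda^*<\infty$ by
\eqref{Kap}. Proposition~\ref{prop-Sou} applies to $u_\lambda$, after a time
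shift if $u_0$ has compact support. If $u^*$ were global, we would have
$Z(0,t_1)<0$ for some $t_1$. This inequality persists for $\lambda$ slightly
larger than $\lambda^*$, and Lemma~\ref{lem-bd}(i) contradicts the definition of
$\lambda^*$. So $u^*$ blows up at a finite time $T$.

For $t<T$, $u^*$ is the limit of the global solutions $u_\lambda$,
$\lambda\nearrow\lambda^*$. Thus it satisfies \eqref{Kap} for all $\sigma>0$, and
$u^*\leq C|x|^{-m}$ for $t\geq T/2$ by Lemma~\ref{lem-bd}(ii). Equivalently,
$\tilde u^*\leq C|y|^{-m}$, so the limit in Proposition~\ref{prop-lim} is not
$\kappa$. If $p\geq p_L$, it is $u_*$ by Theorem~\ref{thm-Lep}. If $p<p_L$, it is
a bell-shaped profile by Theorem~\ref{thm-I}, and the same bound makes the
convergence uniform.

It remains to show the following: if $u=u_\lambda$ blows up at time $T$ and
$\tilde u$ converges to a bell-shaped profile $w$, then $\lambda=\lambda^*$. By
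Lemma~\ref{lem-ell} we can fix $R$ and $\ell'<L$ such that $\Lambda w(R)<0$ and
$R^mw(R)<\ell'$. There is $t_2<T$ such that
$$Z<0\quad\hbox{and}\quad|x|^mu\leq\ell'\qquad
 \hbox{for }\ |x|=R\sqrt{T-t},\quad t_2\leq t<T .$$
By Lemma~\ref{lem-ord}(ii), $Z<0$ also for $|x|\geq R\sqrt{T-t}$.

Put $r_2:=R\sqrt{T-t_2}$ and let $R\sqrt{T-t}\leq|x|\leq r_2$. As $\theta$
decreases from~$1$, the point $(\theta x,\theta^2t)$ reaches the surface
$|x|=R\sqrt{T-t}$ at a time not smaller than $t_2$. Until then,
$$\partial_\theta\bigl[\theta^mu(\theta x,\theta^2t)\bigr]
 =\theta^{m-1}Z(\theta x,\theta^2t)<0 .$$
Hence $|x|^mu(x,t)\leq\ell'$. Since $u$ is decreasing, Lemma~\ref{lem-sup}(ii)
and the comparison principle give
$$u_{\lambda'}(x,T)\leq\ell'|x|^{-m}+\ell'r_2^{-m}\qquad
 \hbox{for all }\lambda'<\lambda .$$
By Lemma~\ref{lem-sup}(i), $u_{\lambda'}(0,T+t_1)\leq C$ with $t_1$ and $C$
independent of $\lambda'$. If $u_{\lambda'}$ is not global, Lemma~\ref{lem-bd}(i)
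implies $t^{m/2}u_{\lambda'}(0,t)\leq(T+t_1)^{m/2}C$ for all $t<T$. This fails for
$\lambda'$ close to $\lambda$, because $u_\lambda(0,t)\to\infty$ as $t\to T$.
Hence $u_{\lambda'}$ is global for such $\lambda'$, and $\lambda=\lambda^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-scal}]
The eigenfunction $\Lambda w$ has eigenvalue $1$ and changes sign, so $\mu>1$.
Let $\phi>0$ be the principal eigenfunction. Put $\eps:=\lambda^*-\lambda$ and
$S_\lambda:=\sup_t\|u_\lambda(\cdot,t)\|_\infty$. We use the variables \eqref{ss}
with the blow-up time $T$ of $u^*$ for all $\lambda\leq\lambda^*$. The function
$d:=\tilde u^*-\tilde u_\lambda>0$ solves $d_s=\cL d$ with a potential
$V_\lambda$ such that
$p\tilde u_\lambda^{p-1}\leq V_\lambda\leq p(\tilde u^*)^{p-1}$.

Fix $\eta\in(0,1/4)$ and choose $s_0$ such that
$|p(\tilde u^*)^{p-1}-pw^{p-1}|\leq\eta/2$ for $s\geq s_0$. Continuous dependence
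and the inequality $u_\lambda\leq(\lambda/\lambda^*)u^*$ give
\begin{equation} \label{d0}
(\eps/\lambda^*)\,\tilde u^*(\cdot,s_0)\leq d(\cdot,s_0)\leq C\eps .
\end{equation}

{\it Lower bound.} Since $w\to0$ at infinity, $(\cL_w-\mu-\eta)(\phi+a)\leq0$ for
a small constant $a>0$. By comparison, $d(0,s)\leq C\eps e^{(\mu+2\eta)s}$. As
$\tilde u^*(0,s)\geq\kappa$, we have $\tilde u_\lambda(0,s)\geq\kappa/2$ at
$s=|\log\eps|/(\mu+2\eta)-C$. Therefore
$S_\lambda\geq c\,\eps^{-m/(2\mu+4\eta)}$.

{\it Upper bound.} Choose a ball $B$ in which the principal Dirichlet eigenvalue
of $\cL_w$ exceeds $\mu-\eta$, and let $\phi_B>0$ be the eigenfunction, extended
by zero. There is $\eta'>0$ such that $V_\lambda\geq pw^{p-1}-\eta$ in $B$
whenever $s\geq s_0$ and $\sup_Bd\leq\eta'$. Let $s_\lambda>s_0$ be the first
time at which $\sup_Bd=\eta'$. By \eqref{d0} and comparison with multiples of
$e^{(\mu-2\eta)s}\phi_B$,
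$$s_\lambda\leq|\log\eps|/(\mu-2\eta)+C,$$
and $s_\lambda\to\infty$ as $\eps\to0$. Put $r_\lambda:=e^{-s_\lambda/2}$. We
claim that $r_\lambda^mS_\lambda$ is bounded as $\eps\to0$. This gives
$S_\lambda\leq C\eps^{-m/(2\mu-4\eta)}$, and the theorem follows by letting
$\eta\to0$.

Consider $U_\lambda(x,\tau):=r_\lambda^mu_\lambda(r_\lambda x,T+r_\lambda^2\tau)$.
Every sequence $\eps\to0$ has a subsequence along which $U_\lambda$ converges,
for $\tau<0$, to a solution
$$U\leq W:=(-\tau)^{-m/2}w(x/\sqrt{-\tau}),\qquad U(\cdot,-1)\neq W(\cdot,-1).$$
Let $\tilde U$ be defined by \eqref{ss} with blow-up time $0$. By the strong
maximum principle, $\tilde U(\cdot,1)\leq w-a\phi_B$ for small $a>0$, and
$w-a\phi_B$ is a supersolution of \eqref{eqw}. The solution starting from it
decreases to a steady state $w_1\leq w$, $w_1\neq w$. The identity
$\int ww_1(w^{p-1}-w_1^{p-1})\rho=0$ shows that $w_1=0$. Thus $\tilde U\to0$
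uniformly, and then $\|\tilde U(\cdot,s)\|_\infty\leq Ce^{-ms/2}$. This means that
$U$ is bounded up to $\tau=0$.

Moreover $U(x,0)\leq\ell|x|^{-m}$, so $U$ is global and tends to zero by
Lemmas~\ref{lem-ell} and~\ref{lem-sup}(i). If $U\equiv0$ then $W-U=W$ at
$\tau=-1$, which we exclude by taking $\eta'<\sup_Bw$. Hence $U>0$, and
$U_\tau(0,\tau_1)<0$ for some $\tau_1>0$. Each $U_\lambda(\cdot,\tau)$ attains
its maximum at the origin, so the convergence $U_\lambda\to U$ extends, in steps
of fixed length, to $[-1,\tau_1+1]$ with a uniform bound. It follows that the
function $Z$ associated with $u_\lambda$ is negative at
$(0,T+r_\lambda^2\tau_1)$ for small $\eps$ in the subsequence. By
Lemma~\ref{lem-bd}(i), $u_\lambda\leq Cr_\lambda^{-m}$ for all
$t\geq T-r_\lambda^2$. For smaller $t$ the same bound follows from
$u_\lambda\leq u^*$ and the type~I estimate. This proves the claim.
\end{proof}

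\end{document}
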